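\documentclass[a4paper,11pt,reqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\hE}{\widehat{\mathcal{E}}}
\newcommand{\hc}{\widehat{c}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\textbf{Dimension of effective resistance metrics and hyperfiniteness of recurrent graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the effective resistance metric of every electrical network has Assouad--Nagata dimension at most three, with a constant independent of the network, and that the value three is attained. The same method shows that uniformly recurrent graphs of bounded degree have asymptotic dimension at most two. Finally, we show that a locally finite Borel graph is hyperfinite as soon as its random walk is recurrent at some prescribed rate, however slow. For this class of graphs, this answers the question of Jackson, Kechris and Louveau of whether amenability implies hyperfiniteness.
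\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and main result}

Let $G=(V,c)$ be a \textbf{network}, that is, a connected, locally finite graph with a conductance $c(x,y)>0$ on each edge. The \textbf{effective resistance} between two vertices is
\[
R(x,y)=\sup_{u:\,0<\cE(u)<\infty}\frac{(u(x)-u(y))^2}{\cE(u)},
\qquad\text{where}\quad
\cE(u)=\sum_{\{x,y\}}c(x,y)(u(x)-u(y))^2 .
\]
This is a metric on $V$. More generally, we call a metric space a \textbf{resistance space} if each of its finite subsets embeds isometrically into the resistance metric of a finite network. Examples include recurrent networks and all spaces carrying a resistance form \cite{Kig}.

Say that a partition of a metric space has \textbf{$r$-multiplicity} at most $k$ if no set of diameter at most $r$ meets more than $k$ parts. The space has \textbf{asymptotic dimension} at most $n$ if for every $r>0$ it has a partition of $r$-multiplicity at most $n+1$ into parts of uniformly bounded diameter. It has \textbf{Assouad--Nagata dimension} at most $n$ if, in addition, the bound on the diameters can be taken to be $Cr$ with $C$ independent of $r$.

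Shortest path metrics of graphs can have any dimension, and the known bounds need structural assumptions. For instance, the asymptotic dimension is at most two for graphs excluding a minor \cite{Bon}, and at most $k$ for graphs whose balls have volume $o(r^{k+1})$ uniformly in the centre \cite{Pap}. Resistance metrics behave differently. Alev, Anari, Lau and Oveis Gharan \cite{AALG} proved that \emph{every} finite network can be cut into pieces of resistance diameter $O(\delta^3|V|/w)$ by deleting a fraction $O(1/\delta)$ of its total conductance $w$. This bounds the number of cut edges on average, but says nothing about how many pieces can come together at one place.

It is therefore natural to ask whether the dimension of resistance metrics is bounded. We have not seen this question in print, and we know of no earlier bound independent of the network. There is no obvious reason for one: resistance metrics need not be doubling, and the underlying graphs are arbitrary. Our main theorem answers the question and gives the exact value.

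\begin{theorem}\label{T:main}
There is an absolute constant $C$ such that the following hold.
\begin{itemize}
\item[(a)] For every $r>0$, every resistance space has a partition of $r$-multiplicity at most $4$ into sets of diameter at most $Cr$. In particular its Assouad--Nagata dimension is at most $3$.
\item[(b)] There is a recurrent network whose resistance metric has asymptotic dimension and Assouad--Nagata dimension both equal to $3$.
\end{itemize}
\end{theorem}

One might have expected the answer to be two, the critical dimension for recurrence. Indeed two is what we find on the level sets of the diagonal of the Green function. The third dimension is the value of that diagonal.

\subsection{Some applications}

\paragraph{Extensions and embeddings.}
Lang and Schlichenmaier \cite{LS} proved two facts about a metric space $(X,d)$ of Assouad--Nagata dimension at most $n$. First, $(X,d^p)$ embeds bi-Lipschitzly into a product of $n+1$ trees for all small $p>0$. Second, Lipschitz maps from subsets of $X$ into a complete Lipschitz $(n-1)$-connected space extend to $X$, with the Lipschitz constant multiplied by a bounded factor. By Theorem \ref{T:main}, both apply to every resistance space with $n=3$. The dimension is unchanged by taking a square root of the metric, so the bound also holds for $\sqrt R$, the canonical metric of the Gaussian free field.

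\paragraph{Uniformly recurrent graphs.}
Write $p_j(x,y)$ for the transition probabilities of the random walk, and set
\[
J_n(x)=\sum_{j=0}^n p_j(x,x).
\]
A connected graph is \textbf{uniformly recurrent} if $\inf_x J_n(x)\to\infty$ as $n\to\infty$.

\begin{theorem}\label{T:uniform}
Every uniformly recurrent graph of bounded degree has asymptotic dimension at most $2$ in its graph metric.
\end{theorem}

The bound is attained by $\ZZ^2$, and no assumption is made on volume growth. Uniformity cannot be dropped: a half-line with larger and larger boxes of $\ZZ^d$ attached to it is recurrent and has asymptotic dimension $d$.

\paragraph{Hyperfiniteness.}
A locally finite Borel graph on a standard Borel space is \textbf{hyperfinite} if its connectedness relation is an increasing union of Borel equivalence relations with finite classes. A central open problem, due to Jackson, Kechris and Louveau \cite{JKL}, is whether every amenable countable Borel equivalence relation is hyperfinite. This is true after discarding a null set for any given measure \cite{CFW}. Without discarding anything, it is known for graphs of polynomial growth \cite{BY}, for graphs of growth $\exp(O(r^\gamma))$ with $\gamma\approx0.15$ \cite{GMRS}, and for treeable relations satisfying a uniform form of amenability \cite{NV}.

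Recurrence is a basic source of amenability, since the normalised Green functions of a recurrent walk are asymptotically invariant. We prove the following.

\begin{theorem}\label{T:Borel}
Let $G$ be a locally finite Borel graph with positive Borel conductances, and let $\psi(n)$ be any sequence tending to infinity. Suppose that every infinite component of $G$ contains a vertex $x$ such that $J_n(x)\ge\psi(n)$ for infinitely many $n$. Then $G$ is hyperfinite.
\end{theorem}

Nothing is assumed about growth, degrees or treeability, and $\psi$ may be as slow as the inverse Ackermann function. Conversely, every hyperfinite relation is generated by a Borel action of $\ZZ$ \cite{JKL}, and so by a graph satisfying the hypothesis. We do need the \emph{same} $\psi$ in all components. We have not been able to remove this condition, and the general problem of \cite{JKL} remains open.

\paragraph{Method of proof.}
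We embed the network into $\ell^2(m)$ using a truncated Green function. The measure $m$ is chosen to dominate the energy of the embedding that it defines. Symmetry of the Green function then forces $m$ to grow at most quadratically, at some scale, around every point (Section \ref{S:embed}). Merging points at these scales produces the partitions (Section \ref{S:merge}).

Several ideas come from earlier work. Reweighting a graph to obtain quadratic growth is the theme of Lee's conformal metrics \cite{Lee}. Berestycki and van Engelenburg \cite{BvE} used sublevel sets of the potential kernel in place of resistance balls to obtain estimates with universal constants, and our truncation is of that kind. Summing a geometric series of potential drops is a classical way to bound resistances, used also in \cite{AALG}. Lemma \ref{L:sep} is Papasoglu's minimal separator argument \cite{Pap}, with the counting of Nabutovsky \cite{Nab}. The gluing in Section \ref{S:upper} is a special case of the Hurewicz-type theorem of \cite{BDLM}. Proving hyperfiniteness through nets at doubling scales and a finite index subrelation goes back to \cite{JKL}.

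\section{Background and notation}

From now on all networks have at least two vertices and are recurrent, which includes the finite case. We refer to \cite[Chapters 2 and 9]{LP} for the standard facts in this section. We write $c(x)=\sum_yc(x,y)$, and $\dist$ for the graph distance. Recall that
\begin{equation}\label{E:escape}
1/R(x,y)=c(x)\,\PP_x(\text{the walk hits $y$ before returning to $x$}),
\end{equation}
and that balls for $R$ are finite, by recurrence.

Fix $t>0$. The \textbf{killed walk} is sent to a cemetery $\partial$ with probability $t/(1+t)$ before each step. Equivalently, each $x$ is joined to $\partial$ with conductance $tc(x)$. Its \textbf{Green function} is
\[
g(x,y)=\frac1{c(y)}\sum_{j\ge0}(1+t)^{-j-1}p_j(x,y),\qquad g(\partial,y)=0.
\]
It is symmetric on $V\times V$, and
\begin{equation}\label{E:gbasic}
\sum_y g(x,y)\,tc(y)=1,\qquad g(x,y)\le(1+t)^{-\dist(x,y)}g(x,x).
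\end{equation}
Since $(1+1/n)^{n+1}\le4$, we also have
\begin{equation}\label{E:gJ}
g(x,x)\ge \frac{J_n(x)}{4c(x)}\qquad\text{when }t=1/n.
\end{equation}

Let $Y\subset V$ be nonempty. The \textbf{trace} on $Y$ has conductances $\hc(x,y)$, for $x\in Y$ and $y\in Y\cup\{\partial\}$, equal to $(1+t)c(x)$ times the probability that the killed walk from $x$ makes its first visit to $Y\cup\{\partial\}$ after time $0$ at $y$. They are symmetric on $Y\times Y$, and we put $\hc(\partial,x)=\hc(x,\partial)$. Functions on $Y$ are extended by $0$ at $\partial$. We write
\[
\cL w(x)=\sum_{y}\hc(x,y)(w(x)-w(y)),\qquad
\hE(u,w)=\frac12\sum_{x,y}\hc(x,y)(u(x)-u(y))(w(x)-w(y)),
\]
with sums over $Y\cup\{\partial\}$, and $\hE(u)=\hE(u,u)$. The Green function of the trace is the restriction of $g$ to $Y$. Thus, for $s\in Y$ and $g_s=g(\cdot,s)$,
\begin{equation}\label{E:repro}
\cL g_s=\mathbf 1_{\{s\}}\ \text{ on }Y,\qquad \hE(u,g_s)=u(s),
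\end{equation}
where $u$ is finitely supported or of the form $g_{s'}$ with $s'\in Y$. Moreover, if $w\ge0$ is bounded and $\cL w\ge0$ on $Y$, then
\begin{equation}\label{E:riesz}
\sum_{y\in Y}g(x,y)\cL w(y)\le w(x),\qquad x\in Y.
\end{equation}

\begin{lemma}\label{L:compare}
Let $x\ne y$, and set $\gamma=g(x,y)$, $a=g(x,x)-\gamma$ and $b=g(y,y)-\gamma$. Then $a,b\ge0$ and
\[
a+b\le R(x,y)\le a+b+ab/\gamma.
\]
In particular $x\mapsto g(x,x)$ is $1$-Lipschitz for $R$. If $x,y\in Y$ and $u$ is finitely supported on $Y$, then
\begin{equation}\label{E:CS}
(u(x)-u(y))^2\le R(x,y)\,\hE(u).
\end{equation}
\end{lemma}

\begin{proof}
We have $a,b\ge0$ by \eqref{E:gbasic}. The function $v=g_x-g_y$ satisfies $v(x)-v(y)=a+b$, and $\hE(v)=a+b$ for every $Y$ containing $x$ and $y$. Taking $Y=V$ gives $\cE(v)\le a+b$, so $R(x,y)\ge a+b$. Then \eqref{E:CS} follows by applying the Cauchy--Schwarz inequality to $u(x)-u(y)=\hE(u,v)$.

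For the upper bound take $Y=\{x,y\}$. The $2\times2$ matrix of $\cL$ is the inverse of that of $g$, whence $1/\hc(x,y)=a+b+ab/\gamma$. The killed walk must survive its first step in order to reach $y$, so \eqref{E:escape} gives $\hc(x,y)\le1/R(x,y)$.
\end{proof}

\begin{lemma}\label{L:compact}
Suppose that every finite subset of a metric space $X$ has a partition of $r$-multiplicity at most $k$ into sets of diameter at most $D$. Then so does $X$.
\end{lemma}

\begin{proof}
View partitions as equivalence relations, hence as points of the compact space $\{0,1\}^{X\times X}$. Each of the requirements involves only finitely many points of $X$, and every finite set of requirements can be met.
\end{proof}

\section{An embedding with quadratic growth}\label{S:embed}

\subsection{The standing assumptions}

We make no attempt to optimise constants, and fix
\[
L=10^5,\qquad \Lambda=50L,\qquad N=4\Lambda^2,\qquad M=1600\Lambda^4 .
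\]
In this section and the next, the \textbf{standing assumptions} are that $t>0$, that $h>M$, and that $Y$ is a nonempty subset of $\{x:g(x,x)\ge h\}$. Define
\[
\varphi(\tau)=\min\{M,(\tau-h+M)_+\},\qquad K(x,y)=\varphi(g(x,y)).
\]
The kernel $K$ is symmetric on $Y$ and $K(\partial,\cdot)=0$. By Lemma \ref{L:compare},
\[
K(x,x)=M,\qquad K(x,y)\ge M-R(x,y)\qquad(x,y\in Y).
\]
We say that $x,y\in Y$ are \textbf{linked} if $K(x,y)>0$, that is, if $g(x,y)>h-M$. By \eqref{E:gbasic}, each vertex is linked to only finitely many others.

\subsection{Choice of the measure}

For $s,y\in Y$, the energy of $K(\cdot,s)$ at $y$ is
\[
\Gamma_s(y)=\sum_{z\in Y\cup\{\partial\}}\hc(y,z)\big(K(y,s)-K(z,s)\big)^2 .
\]

\begin{lemma}\label{L:energy}
For all $x,s\in Y$, we have $\sum_{y\in Y}g(x,y)\Gamma_s(y)\le2M\,g(x,s)$.
\end{lemma}

\begin{proof}
Let $\Psi(\alpha)=\int_0^\alpha(M-\varphi(\tau))\,d\tau$. Since $0\le\varphi'\le1$, for all $\alpha,\beta\ge0$ we have
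\[
\Psi(\alpha)-\Psi(\beta)-\Psi'(\alpha)(\alpha-\beta)=\int_\alpha^\beta(\varphi(\tau)-\varphi(\alpha))\,d\tau\ge\frac12(\varphi(\beta)-\varphi(\alpha))^2 .
\]
Take $\alpha=g_s(y)$ and $\beta=g_s(z)$, multiply by $\hc(y,z)$ and sum over $z$. Since $\Psi'\ge0$ and $\cL g_s\ge0$, the function $w=\Psi\circ g_s$ satisfies $\cL w\ge\Gamma_s/2$. As $0\le w\le Mg_s$, the lemma follows from \eqref{E:riesz}.
\end{proof}

\begin{proposition}\label{P:measure}
There is a function $m:Y\to(0,\infty)$ such that
\[
\sum_{s\in Y}m(s)\Gamma_s(y)\le4M\,m(y)\qquad\text{for all }y\in Y.
\]
\end{proposition}

\begin{proof}
Set $m_0(y)=tc(y)$ and $m_{j+1}(y)=(4M)^{-1}\sum_sm_j(s)\Gamma_s(y)$. By \eqref{E:gbasic}, Lemma \ref{L:energy} and induction, $\sum_{y\in Y}g(x,y)m_j(y)\le2^{-j}$ for every $x\in Y$. Hence $m=\sum_{j\ge0}m_j$ is finite everywhere, and $\sum_sm(s)\Gamma_s(y)=4M(m(y)-m_0(y))$.
\end{proof}

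We regard $m$ as a measure and define a pseudometric on $Y\cup\{\partial\}$ by
\[
d(x,y)^2=\sum_{s\in Y}m(s)\big(K(x,s)-K(y,s)\big)^2 .
\]
In these terms Proposition \ref{P:measure} says that
\begin{equation}\label{E:self}
\sum_z\hc(y,z)\,d(y,z)^2\le4M\,m(y),\qquad y\in Y.
\end{equation}
Write $B(x,r)=\{y\in Y:d(x,y)<r\}$ and $\lambda(x)=d(x,\partial)<\infty$. If $K(x,\cdot)$ and $K(y,\cdot)$ have disjoint supports then $d(x,y)\ge\lambda(x)$. Therefore
\begin{equation}\label{E:link}
y\in B(x,\lambda(x))\quad\Longrightarrow\quad\text{$x$ and $y$ are linked to a common vertex.}
\end{equation}
In particular $B(x,\lambda(x))$ is finite. Finally, we measure the size of the unit resistance ball around $x$ by
\[
\rho(x)=\max\Big\{\sqrt{m(x)},\ \max\{d(x,y):y\in Y,\ R(x,y)\le1\}\Big\}.
\]
The next lemma says that the embedding can stretch this ball only if there is a comparable amount of mass nearby.

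\begin{lemma}\label{L:mass}
For every $x\in Y$ there is a finite set $U\subset B(x,\rho(x))$ such that $m(U)\ge\rho(x)^2/(8M)$ and $K(x,\cdot)\ge M-2$ on $U$.
\end{lemma}

\begin{proof}
Write $\rho=\rho(x)$. If $\rho=\sqrt{m(x)}$, take $U=\{x\}$. Otherwise $\rho=d(x,y)$ for some $y\in Y$ with $R(x,y)\le1$.

Let $w=(K(\cdot,x)-M+2)_+$. It is finitely supported, and it is a nondecreasing $1$-Lipschitz function of $g_x$. Hence $\hE(w)\le\hE(w,g_x)=w(x)=2$. Put
\[
u=\min\big\{(1-d(\cdot,x)/\rho)_+,\ w/2\big\},\qquad U=\{u>0\}.
\]
Then $U$ is a finite subset of $B(x,\rho)$ on which $K(x,\cdot)>M-2$. Also $u(x)=1$ and $u(y)=0$. Only edges with an endpoint in $U$ contribute to $\hE(u)$, so \eqref{E:CS} and \eqref{E:self} give
\[
1\le\hE(u)\le\frac1{\rho^2}\sum_{z\in U}\sum_{z'}\hc(z,z')\,d(z,z')^2+\frac{\hE(w)}4\le\frac{4M\,m(U)}{\rho^2}+\frac12 .\qedhere
\]
\end{proof}

\subsection{Existence of a doubling scale}

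For a finite nonempty set $U\subset Y$, let $K(x,U)=m(U)^{-1}\sum_{s\in U}m(s)K(x,s)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{E:avg}
|K(x,U)-K(y,U)|\le\frac{d(x,y)}{\sqrt{m(U)}},\qquad \lambda(x)\ge K(x,U)\sqrt{m(U)} .
\end{equation}
The following consequence of the symmetry of $K$ is the key estimate.

\begin{lemma}\label{L:sym}
If $U\subset U'\subset B(x,r)$ are finite and nonempty, then $|K(x,U')-K(x,U)|\le2r/\sqrt{m(U)}$.
\end{lemma}

\begin{proof}
Let $\overline K$ be the average of $K$ over $U\times U'$ with respect to $m\otimes m$. By symmetry, $\overline K$ is both the average of $K(y,U')$ over $y\in U$ and the average of $K(y,U)$ over $y\in U'$. By \eqref{E:avg}, it is within $r/\sqrt{m(U')}$ of $K(x,U')$ and within $r/\sqrt{m(U)}$ of $K(x,U)$.
\end{proof}

\begin{definition}
An integer $n\in\ZZ$ is a \textbf{doubling scale} for $x\in Y$ if
\[
\rho(x)\le\Lambda^n,\qquad\Lambda^{n+1}\le\lambda(x),\qquad m\big(B(x,\Lambda^{n+1})\big)\le N\,m\big(B(x,\Lambda^n)\big).
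\]
\end{definition}

Since $N=4\Lambda^2$, the last condition expresses quadratic growth between the two radii. The first two conditions show that each vertex has finitely many doubling scales.

\begin{proposition}\label{P:doubling}
Every $x\in Y$ has a doubling scale.
\end{proposition}

\begin{proof}
Suppose that $x$ has none. Let $n_0$ be the least integer with $\Lambda^{n_0}\ge\rho(x)$. Set $r_j=\Lambda^{n_0+j}$, $B_j=B(x,r_j)$ and $\varepsilon=\Lambda\sqrt{8M}$. Our choice of $M$ ensures that
\begin{equation}\label{E:M}
2+6\Lambda\varepsilon\le M/2 .
\end{equation}
We prove by induction on $j\ge0$ that
\begin{equation}\label{E:induct}
r_j\le\lambda(x),\qquad r_j\le2^{-j}\varepsilon\sqrt{m(B_j)},\qquad K(x,B_j)\ge M-2-2\varepsilon-4\Lambda\varepsilon(1-2^{-j}).
\end{equation}
The first inequality ensures that $B_j$ is finite, and it is absurd for large $j$.

Let $U\subset B_0$ be as in Lemma \ref{L:mass}. Then $r_0\le\Lambda\rho(x)\le\varepsilon\sqrt{m(U)}$. By \eqref{E:avg} and \eqref{E:M}, we have $\lambda(x)\ge(M-2)r_0/\varepsilon\ge r_0$. Lemma \ref{L:sym} gives $K(x,B_0)\ge M-2-2\varepsilon$. This proves \eqref{E:induct} for $j=0$.

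Now assume \eqref{E:induct} for $j$. Then $K(x,B_j)\ge M/2$ by \eqref{E:M}, so
\[
\lambda(x)\ge\frac M2\sqrt{m(B_j)}\ge\frac{Mr_j}{2\varepsilon}\ge r_{j+1}.
\]
As $n_0+j$ is not a doubling scale, we must have $m(B_{j+1})>4\Lambda^2m(B_j)$. This gives the second inequality for $j+1$. Finally, by Lemma \ref{L:sym},
\[
K(x,B_j)-K(x,B_{j+1})\le\frac{2r_{j+1}}{\sqrt{m(B_j)}}\le2\Lambda\varepsilon2^{-j},
\]
which gives the third.
\end{proof}

\section{Merging at doubling scales}\label{S:merge}

The doubling scale depends on the vertex, and neighbouring vertices may have very different ones. We deal with this by treating all the scales in increasing order. At a single scale we use the following form of the argument of \cite{Pap,Nab}.

\begin{lemma}\label{L:sep}
Let $H$ be a finite graph in which every ball of radius $L$ has at most $N$ vertices. Then its vertices can be partitioned into sets of diameter at most $2L$, measured in $H$, so that every clique meets at most three parts.
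\end{lemma}

\begin{proof}
Let $Z_3$ be the vertex set. For $k=3,2,1$ in turn, choose $Z_{k-1}\subset Z_k$ of minimal cardinality such that every component of the subgraph induced by $Z_k\setminus Z_{k-1}$ has diameter at most $2L$ in $H$.

Fix a vertex $v$, and let $D_j$ and $S_j$ be the ball and the sphere of radius $j$ around it. For $j<L$, the set $(Z_{k-1}\setminus D_j)\cup(Z_k\cap S_{j+1})$ is a competitor to $Z_{k-1}$. Indeed, each component of its complement in $Z_k$ lies either in $D_j$ or in a component of $Z_k\setminus Z_{k-1}$. By minimality,
\[
|Z_{k-1}\cap D_j|\le|Z_k\cap S_{j+1}| .
\]
If $v\in Z_0$, summing over $j$ and inducting on $k$ gives $|Z_k\cap D_j|\ge\binom jk$ for $j\le L$. This is impossible, since $\binom L3>10^{14}=N$. Hence $Z_0$ is empty, and the components of the three sets $Z_k\setminus Z_{k-1}$ form the required partition.
\end{proof}

\begin{proposition}\label{P:merge}
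Under the standing assumptions there is a map $T:Y\to Y$ with the following properties.
\begin{itemize}
\item[(i)] Every $y\in Y$ is joined to $T(y)$ by a chain of at most four links.
\item[(ii)] If $A\subset Y$ has $R$-diameter at most $1$, then $|T(A)|\le N$. If $Y$ is finite, then $|T(A)|\le3$.
\end{itemize}
\end{proposition}

\begin{proof}
\textbf{One scale.} Let $n\in\ZZ$. Among the vertices for which $n$ is a doubling scale, choose a maximal set $S_n$ with pairwise $d$-distances at least $2\Lambda^n$. Let $H_n$ be the graph on $S_n$ joining distinct points at $d$-distance at most $12\Lambda^n$.

Let $v\in S_n$ and $B^*=B(v,(12L+1)\Lambda^n)$, a finite set. If $s$ is within $L$ steps of $v$ in $H_n$, then
\[
B(s,\Lambda^n)\subset B^*\subset B(s,\Lambda^{n+1}).
\]
So $m(B(s,\Lambda^n))\ge m(B^*)/N$. The balls $B(s,\Lambda^n)$ are disjoint, and therefore every ball of radius $L$ in $H_n$ has at most $N$ vertices.

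If $Y$ is finite, apply Lemma \ref{L:sep} to $H_n$ and let $q_n:S_n\to S_n$ send each part to one of its points. Otherwise let $q_n$ be the identity. In both cases $d(s,q_n(s))\le24L\Lambda^n$.

Now define $T_n:Y\to Y$ as follows. If some $s\in S_n$ has $d(y,s)<4\Lambda^n$, choose one such point, call it $\sigma_n(y)$, and set $T_n(y)=q_n(\sigma_n(y))$. Otherwise set $T_n(y)=y$. Then
\begin{equation}\label{E:step}
d(y,T_n(y))\le(24L+4)\Lambda^n\le\Lambda^{n+1}/2 .
\end{equation}

\textbf{Composition.} For $y\in Y$, let $P(y)$ be the set of pairs $(n,s)$ with $s\in S_n$ and $d(y,s)<5\Lambda^n$. For such a pair we have $y\in B(s,\lambda(s))$. By \eqref{E:link} there are finitely many possible $s$, and each has finitely many doubling scales. So $P(y)$ is finite.

In particular $T_n(y)=y$ for all sufficiently negative $n$. We may therefore define $(y_n)_{n\in\ZZ}$ by $y_n=y$ for all sufficiently negative $n$, and $y_{n+1}=T_n(y_n)$. By \eqref{E:step},
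\begin{equation}\label{E:drift}
d(y,y_n)<\Lambda^n .
\end{equation}
Whenever $\sigma_n(y_n)$ is defined, it follows that $(n,\sigma_n(y_n))\in P(y)$. This happens for only finitely many $n$, so $y_n$ is eventually constant. Let $T(y)$ be its final value.

\textbf{Proof of (i).} If $T(y)\ne y$, let $n$ be the last index for which $s=\sigma_n(y_n)$ is defined. Both $y$ and $T(y)=q_n(s)$ lie in $B(s,\Lambda^{n+1})\subset B(s,\lambda(s))$. Now apply \eqref{E:link} twice.

\textbf{Proof of (ii).} Pick $x\in A$ and, by Proposition \ref{P:doubling}, a doubling scale $n$ for $x$. By maximality, some point of $S_n$ lies in $B(x,2\Lambda^n)$. For $y\in A$ we have $d(x,y)\le\rho(x)\le\Lambda^n$, so $d(x,y_n)<2\Lambda^n$ by \eqref{E:drift}. Hence $\sigma_n(y_n)$ is defined and lies in $B(x,6\Lambda^n)$.

The points $\sigma_n(y_n)$, $y\in A$, therefore form a clique of $H_n$. So $y_{n+1}$ takes at most $N$ values as $y$ ranges over $A$, and at most three if $Y$ is finite. Since $T(y)$ is determined by $y_{n+1}$, this proves (ii).
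\end{proof}

When $g(x,x)$ is nearly constant on $Y$, linked vertices are close for $R$. Put $C_0=12(M+1)$.

\begin{corollary}\label{C:slab}
Let $r>0$, $h\ge(2M+1)r$ and $Y\subset\{x:h\le g(x,x)\le h+r\}$. There is a map $T:Y\to Y$ such that $R(y,T(y))\le C_0r$ for all $y\in Y$, and $|T(A)|\le N$ whenever $A\subset Y$ has $R$-diameter at most $r$. If $Y$ is finite, $N$ may be replaced by $3$.
\end{corollary}

\begin{proof}
Multiplying the conductances by $r$ divides $R$ and $g$ by $r$, so we may assume that $r=1$. If $x\ne y$ are linked then, in the notation of Lemma \ref{L:compare}, we have $a,b\le M+1\le\gamma$. Hence $R(x,y)\le3(M+1)$, and Proposition \ref{P:merge} applies.
\end{proof}

\section{Upper bounds on the dimension}\label{S:upper}

\subsection{Resistance spaces}

Corollary \ref{C:slab} shows that slabs of the function $x\mapsto g(x,x)$ are two-dimensional. It remains to glue the slabs together at the cost of one more dimension.

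\begin{proof}[Proof of Theorem \ref{T:main}(a)]
By Lemma \ref{L:compact} and scaling, it suffices to treat a finite network and $r=1$. Set $r_1=40C_0+7$. By \eqref{E:gJ} we can choose $t$ so small that $f(x):=g(x,x)\ge(2M+1)r_1+20$ for all $x$. Recall that $f$ is $1$-Lipschitz, and let $V_j=\{10j\le f<10j+10\}$.

\textbf{A fine colouring.} Apply Corollary \ref{C:slab} to each nonempty $V_j$ with $r=10$. The fibres of the resulting map partition $V_j$ into cells of diameter at most $20C_0$, with $10$-multiplicity at most $3$.

For $x\in V_j$, let $I_k(x)$ be the set of cells of $V_j$ containing a point within distance $k$ of $x$. Then $|I_0(x)|=1$ and $|I_3(x)|\le3$. Define the \emph{colour} $k(x)$ to be the least $k\in\{1,2,3\}$ such that $|I_k(x)|\le k$. For this $k$ we have $|I_{k-1}(x)|\ge k$. So $I_{k-1}(x)=I_k(x)$, and this set, which we call $I(x)$, has exactly $k$ elements.

For each possible value of $I(x)$ fix a point in one of its cells, and let $\pi(x)$ be the point fixed for $I(x)$. Then $\pi(x)\in V_j$ and $R(x,\pi(x))\le20C_0+3$. If $x,y\in V_j$ have the same colour $k$ and $R(x,y)\le1$, then $I_{k-1}(y)\subset I_k(x)$. Both sets have $k$ elements, so $I(y)=I(x)$ and $\pi(y)=\pi(x)$.

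\textbf{Gluing.} For $x\in V_j$, set
\[
\ell(x)=\begin{cases}j&\text{if }f(x)\ge10j+2k(x),\\ j-1&\text{otherwise.}\end{cases}
\]
Let $T^{(\ell)}$ be the map given by Corollary \ref{C:slab} on $V_\ell\cup V_{\ell+1}$ with $r=r_1$. We partition $V$ according to the label
\[
\big(\ell(x),\,T^{(\ell(x))}(\pi(x))\big).
\]
Each part has diameter at most $C:=2(20C_0+3+C_0r_1)$.

Let $A$ have diameter at most $1$. If $\ell$ is constant on $A$, then $A$ carries at most three labels, because $\pi(A)$ has diameter at most $r_1$. This covers the case where $A$ meets two of the sets $V_j$, since $\ell=j$ on $\{10j+6\le f<10j+12\}$.

Otherwise $A$ lies in a single $V_j$. The label of $x\in A$ is then determined by $k(x)$ and $\ell(x)$. The thresholds $10j+2k$ are spaced $2$ apart, and $f$ varies by at most $1$ on $A$. So there is at most one colour on which $\ell$ takes two values, and $A$ carries at most four labels.
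\end{proof}

\subsection{Uniformly recurrent graphs}

\begin{proof}[Proof of Theorem \ref{T:uniform}]
Fix $r\ge1$ and give each edge conductance $r$, so that $R\le\dist/r$. By \eqref{E:gJ} and the assumptions, there is an $n$ such that, with $t=1/n$, we have $g(x,x)\ge2M$ for all $x$. Apply Proposition \ref{P:merge} with $h=2M$ to any finite set $Y$.

By \eqref{E:gbasic} we have $g(x,x)\le n$, and so linked vertices satisfy $(1+t)^{\dist(x,y)}\le n$. Thus the fibres of $T$ have graph diameter at most $8\log n/\log(1+t)$, a bound independent of $Y$. A subset of $Y$ of graph diameter at most $r$ has $R$-diameter at most $1$, so it meets at most three fibres. We conclude by Lemma \ref{L:compact}.
\end{proof}

\section{A network of dimension three}

We prove Theorem \ref{T:main}(b) by adding to a planar grid some vertices which represent averages over squares of many different sizes. In this section $C'$ denotes an absolute constant which may change from line to line.

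Fix an integer $k\ge2$ and let $W=2^{3k^3}$. Start from the grid $\{0,\dots,W-1\}^2$, with conductance $k^2$ on every edge. For $0\le i\le k^2$, call the dyadic squares of side $2^{ki}$ the squares of \textbf{level} $i$. For each such square $Q$ add a vertex $z_Q$, joined to every point of $Q$ with conductance $1/|Q|$. Call the resulting network $G_k$. To a square $Q$ of level $i$ we associate the closed \textbf{brick} $(Q+[0,1]^2)\times[i,i+1]$. The bricks tile the box $[0,W]^2\times[0,k^2+1]$.

For a lattice square $Q$, let $u_Q$ be the mean of $u$ on $Q$, and let $D_Q(u)$ be the sum of the squared increments of $u$ along the grid edges in $Q$. Write $D(u)$ for this sum over the whole grid. We use the usual Poincar\'e inequality
\begin{equation}\label{E:poincare}
\frac1{|Q|}\sum_{x\in Q}(u(x)-u_Q)^2\le C'D_Q(u).
\end{equation}

\begin{lemma}\label{L:bricks}
There are absolute constants $r_0,c_0>0$ such that the following hold in $G_k$.
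\begin{itemize}
\item[(i)] If the bricks of $Q$ and $Q'$ intersect, then $R(z_Q,z_{Q'})\le r_0$.
\item[(ii)] If they meet opposite faces of the box, then $R(z_Q,z_{Q'})\ge c_0k$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The levels of $Q$ and $Q'$ differ by at most one. We can pass from $Q$ to $Q'$ in at most $k+2$ steps, each between two nested lattice squares whose sides differ by a factor of $2$. To see this, double the smaller square at most $k$ times, and then use a common square of twice the side. By \eqref{E:poincare}, each step changes the mean of $u$ by at most $C'\sqrt{D(u)}\le C'\sqrt{\cE(u)}/k$. Also $|u(z_Q)-u_Q|\le\sqrt{\cE(u)}$ by Jensen's inequality, and likewise for $Q'$. Hence $|u(z_Q)-u(z_{Q'})|\le C'\sqrt{\cE(u)}$ for every $u$.

(ii) For a grid point $p$ and $\alpha\ge0$, let
\[
w(x)=\min\big\{k^3,\ (\log_2\|x-p\|_\infty-\alpha)_+\big\},
\]
with $w(p)=0$. Extend $w$ to $G_k$ by setting $w(z_P)=w_P$ for every square $P$ of every level. Each dyadic annulus around $p$ contributes at most $C'$ to $D(w)$, so $D(w)\le C'k^3$. By \eqref{E:poincare}, the added edges of each level contribute at most $C'D(w)$ to $\cE(w)$. There are $k^2+1$ levels, so $\cE(w)\le C'k^5$. It now suffices to choose $p$ and $\alpha$ so that $w_Q=0$ and $w_{Q'}\ge k^3/2$.

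If the faces are the bottom and the top, we may assume that $Q=\{p\}$ has level $0$ and that $Q'$ has side $2^{k^3}$. Take $\alpha=0$. Then $w\ge k^3-2$ on at least three quarters of $Q'$, which is enough. For the other pairs of faces take $p\in Q$ and $\alpha=k^3$. Then $w=0$ on $Q$ and $w=k^3$ on $Q'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(b)]
Consider a partition of $G_k$ into sets of diameter less than $c_0k$. For each part, take the union of the bricks of those $Q$ for which $z_Q$ is in that part. These closed sets cover the box, and none of them meets two opposite faces. Lebesgue's covering theorem \cite{HW} says that in such a cover of a three-dimensional box, some point belongs to at least four of the sets. By Lemma \ref{L:bricks}(i), the partition has $r_0$-multiplicity at least $4$.

Now join $G_k$ to $G_{k+1}$ by a single edge of unit conductance, for every $k\ge2$. The resulting network is recurrent, and the resistances within each $G_k$ are unchanged. So it has no partition of $r_0$-multiplicity at most $3$ into uniformly bounded sets, and its asymptotic dimension is at least $3$. Part (a) gives the matching upper bound for both dimensions.
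\end{proof}

\section{Hyperfiniteness of recurrent Borel graphs}

We use three results from descriptive set theory.
\begin{itemize}
\item By the Lusin--Novikov theorem, sums over the classes of a countable Borel equivalence relation, and choices from nonempty Borel-defined subsets of these classes, can be made in a Borel way.
\item Every locally finite Borel graph has a Borel maximal independent set \cite[Section 4]{KST}.
\item If $F\subset E$ are countable Borel equivalence relations, $F$ is hyperfinite, and every $E$-class contains finitely many $F$-classes, then $E$ is hyperfinite \cite[Proposition 1.3]{JKL}.
\end{itemize}

Let $G$ be a Borel network with recurrent components, and let $Y$ be a Borel set as in Corollary \ref{C:slab}. Carry out the construction of $T$ in each component, taking every $q_n$ to be the identity. The functions $R$, $g$, $\hc$, $m$ and $d$ are given by explicit series and are Borel. Each $S_n$ is a maximal independent set in a Borel graph, which is locally finite by \eqref{E:link}. The only other choices are those of $\sigma_n$. Hence \emph{Corollary \ref{C:slab} holds with a Borel map $T$ and the bound $N$}.

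\begin{proof}[Proof of Theorem \ref{T:Borel}]
We may discard the finite components. The remaining ones are recurrent. Replacing $\psi(n)$ by $\inf_{j\ge n}\psi(j)$, we may assume that $\psi$ is nondecreasing.

Let $r_k=(10C_0)^k$, and choose integers $1\le n_0<n_1<\cdots$ with $\psi(n_{k-1})\ge kr_k$. Let $g^{(k)}$ be the Green function with $t=1/n_k$. Suppose that $x$ is as in the statement. For infinitely many $k$, there is an $n\in[n_{k-1},n_k]$ with $J_n(x)\ge\psi(n)$, and then $J_{n_k}(x)\ge kr_k$. By \eqref{E:gJ},
\begin{equation}\label{E:io}
g^{(k)}(x,x)\ge(2M+2)r_k\qquad\text{for infinitely many }k.
\end{equation}

For each $k\ge1$, apply the Borel form of Corollary \ref{C:slab} with $r=r_k$ to each of the slabs
\[
\{y:ir_k\le g^{(k)}(y,y)<(i+1)r_k\},\qquad i=2M+1,\,2M+2,\dots
\]
Combine the resulting maps, and the identity outside these slabs, into one Borel map $\Theta_k$. It moves each point by at most $C_0r_k$ for $R$.

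Let $\Phi_k=\Theta_k\circ\cdots\circ\Theta_1$. Then $R(y,\Phi_k(y))\le2C_0r_k=r_{k+1}/5$. Since balls for $R$ are finite, the relations
\[
F_k=\{(y,z):\Phi_k(y)=\Phi_k(z)\}
\]
have finite classes. They are Borel and increasing, so $F=\bigcup_kF_k$ is a hyperfinite subrelation of the connectedness relation.

Let $A$ be a finite subset of a component, and let $x$ be a vertex of that component satisfying \eqref{E:io}. For all large $k$, the set $\Phi_{k-1}(A)\cup\{x\}$ has $R$-diameter at most $r_k$. Choose such a $k$ for which the inequality in \eqref{E:io} holds. By Lemma \ref{L:compare}, the set $\Phi_{k-1}(A)$ is then contained in the union of two of the slabs. Therefore $|\Phi_k(A)|\le2N$.

As $A$ was arbitrary, every component contains at most $2N$ classes of $F$. So $G$ is hyperfinite.
\end{proof}

\begin{remark}
The sequence $\psi$ is used only to choose the killing rates $1/n_k$ in advance, so that \eqref{E:io} holds in every component. For an arbitrary recurrent Borel graph, each component admits such a choice, but we do not know how to make the choices in a Borel way.
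\end{remark}

\end{document}
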